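\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Hp}{H_{\mathrm{per}}}
\newcommand{\Up}{U_{\mathrm{per}}}
\newcommand{\qm}{q_{\mathrm{min}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[The Polaron in a Disordered Crystal]{Lifshits Tails and Anderson Localization \\ for the Fr\"ohlich Polaron}
\author{Claude}
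\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an electron in $\R^d$, $d\le 3$, which moves in a periodic plus a random potential and is coupled to a quantized field of optical phonons. The main example is Fr\"ohlich's polaron without ultraviolet cutoff. For every strength of the coupling and of the disorder, we prove that near its lower edge the spectrum of the coupled system is pure point, with exponentially decaying eigenvectors and dynamical localization. We also show that the integrated density of states has a Lifshits tail with exponent $d/2$. The proof treats the polaron as a partially periodic operator with infinitely many transverse variables. It extends the comparison method of Kirsch and Warzel [J. Funct. Anal. {\bf 230} (2006) 222] to this situation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Model}
We consider the random polaron Hamiltonian
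\begin{equation}\label{eq:H}
 H:=-\Delta+V(x)+\cN-a(v_x)-a^*(v_x)
\end{equation}
on $\mathcal H:=L^2(\R^d;\mathcal F)$ with $d\in\{1,2,3\}$. It describes an electron at position $x$ in an imperfect ionic crystal, together with the optical phonons of that crystal. Here $\mathcal F$ is the bosonic Fock space over $L^2(\R^d)$, with number operator $\cN$, vacuum $\Omega$, and annihilation and creation operators $a$, $a^*$. Phonons are described in position space. A vector $\Psi\in\mathcal H$ is thus a sequence of functions $\Psi^{(n)}(x;y_1,\dots,y_n)$, $n\ge0$, which are symmetric in the $y_j$. We write $v_x:=v(\cdot-x)$ and impose the following on the form factor $v$.
\medskip
\begin{itemize}
\item[{\bf F}] \begin{itemize}
 \item[1.] $v$ is a non-negative tempered distribution whose Fourier transform $\hat v$ is a function.
 \item[2.] $\displaystyle\sup_{p\in\R^d}\int\frac{|\hat v(k)|^2}{1+|k-p|^2}\,dk<\infty$.
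\end{itemize}
\end{itemize}
\medskip
Fr\"ohlich's model \cite{Fr54} is the case $d=3$, $v(y)=\mathrm{const}\,\sqrt\alpha\,|y|^{-2}$. It satisfies F for every coupling constant $\alpha>0$, since $\hat v$ is a multiple of $|k|^{-1}$. So do its analogues $v\propto|y|^{-3/2}$ for $d=2$ and $v\propto\delta$ for $d=1$. None of these is square-integrable, and \eqref{eq:H} is defined by its quadratic form (see Subsection~\ref{sub:basic}).

The potential is the sum of a crystal part and an alloy-type part,
\begin{equation}
 V(x):=U(x)+\sum_{i\in\Z^d}q_i\,f(x-i).
\end{equation}
The $q_i$ are independent random variables with a common distribution $P_0$. Our standing assumptions, in addition to F, are:
\medskip
\begin{itemize}
\item[{\bf B}] $U$ is real, bounded and $\Z^d$-periodic.
\smallskip
\item[{\bf R1}] $\supp P_0$ is compact and has more than one point. We set $\qm:=\min\supp P_0$.
\smallskip
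\item[{\bf R2}] $f\ge0$ is bounded, vanishes outside $]-\frac12,\frac12[^d$, and is bounded away from zero on some non-empty open set.
\end{itemize}
\medskip
No symmetry of $U$ or $f$ and no covering condition is required. We split
\begin{equation}
 H=\Hp+W,\qquad W:=\sum_{i\in\Z^d}\rho_i\,f(\cdot-i)\ge0,\qquad \rho_i:=q_i-\qm .
\end{equation}
The background operator $\Hp$ is \eqref{eq:H} with the potential $\Up:=U+\qm\sum_i f(\cdot-i)$. A periodic potential is therefore present even for $U=0$, unless $\qm=0$.

Let $T_i$, $i\in\Z^d$, be the unitary which shifts the electron and all phonons by $i$. The operator $\Hp$ commutes with the $T_i$, and $H$ is ergodic with respect to them.

\begin{proposition}\label{prop:bottom}
The spectrum of $H$ is almost surely non-random, and its infimum equals $E_0:=\inf\spec\Hp$.
\end{proposition}

The first claim is the usual consequence of ergodicity. The second is checked in Subsection~\ref{sub:lower}.

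\subsection{Main results}
For $x\in\Z^d$ and $L\in\mathbb N_0$ let $\Lambda_L(x):=x+\,]-L-\frac12,L+\frac12[^d$ and $\Lambda_L:=\Lambda_L(0)$. We denote by $\chi_x$ the indicator function of $\Lambda_0(x)$, acting on the electron variable. Distances in $\Z^d$ are taken in the maximum norm.

We write $H_\Lambda$ for the restriction of $H$ to $L^2(\Lambda;\mathcal F)$ with Dirichlet boundary conditions for the electron. The phonons are not confined. For a self-adjoint operator $A$ we let $N(A,E)$ be the rank of its spectral projection onto $]-\infty,E]$. Our first result defines the integrated density of polaron states at low energies.

\begin{theorem}\label{thm:IDS}
There is $\delta>0$ such that for every $E\le E_0+\delta$ the limit
\begin{equation}
 N(E):=\lim_{L\to\infty}\frac{N(H_{\Lambda_L},E)}{|\Lambda_L|}
\end{equation}
exists almost surely, and is finite and non-random.
\end{theorem}

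Some restriction on the energy is unavoidable, because $H_\Lambda$ has essential spectrum as soon as there is enough energy for a free phonon. To determine the behavior of $N$ at $E_0$ we add the condition
\medskip
\begin{itemize}
\item[{\bf R3}] $P_0([\qm,\qm+\eps])\ge\eps^\kappa$ for some $\kappa>0$ and all small $\eps>0$.
\end{itemize}

\begin{theorem}\label{thm:Lif}
If R3 holds, then
\begin{equation}
 \lim_{E\downarrow E_0}\frac{\ln|\ln N(E)|}{\ln(E-E_0)}=-\frac d2 .
\end{equation}
\end{theorem}

Our main result is localization. It does not need R3, but it needs some regularity of the disorder:
\medskip
\begin{itemize}
\item[{\bf R4}] There are $C,\mu>0$ with $P_0(J)\le C|J|^\mu$ for every interval $J$.
\end{itemize}

\begin{theorem}\label{thm:loc}
If R4 holds, there is an interval $I=[E_0,E_1]$, $E_1>E_0$, with the following properties.
\begin{itemize}
\item[a)] Almost surely the spectrum of $H$ in $I$ is pure point. There is a non-random $\gamma>0$ such that almost surely every eigenvector $\Psi$ with eigenvalue in $I$ obeys $\|\chi_x\Psi\|\le C_\Psi\,e^{-\gamma|x|}$.
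\item[b)] There are $C,c>0$ such that for all $x,y\in\Z^d$
\begin{equation}\label{eq:corr}
 \EE\Big[\sup_{|F|\le1}\big\|\chi_x\,F(H)\,1_I(H)\,\chi_y\big\|\Big]\le C\exp\big(-c|x-y|^{1/10}\big),
\end{equation}
where $F$ runs through the Borel functions. In particular, for every $p>0$ and every compact $B\subset\R^d$,
\begin{equation}\label{eq:mom}
 \EE\Big[\sup_{t\in\R}\big\||x|^p\,e^{-itH}\,1_I(H)\,1_B\big\|\Big]<\infty .
\end{equation}
\end{itemize}
\end{theorem}

Part a) is a statement about the full space $\mathcal H$. It excludes the escape of phonons as well as that of the electron.

The question whether Anderson localization survives the coupling to phonons has been studied in physics with approximate methods; see \cite{BF02,BAF04} and the references there. The closest rigorous work we know is by Mavi and Schenker \cite{MS18}. They treat the Holstein model, a lattice version of \eqref{eq:H}, under the hypothesis that the hopping amplitude is small. They obtain resolvent bounds and a form of dynamical localization for the position of the particle. Their bounds leave room for resonant tunneling between field configurations.

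As far as we know, no localization result was available for a polaron in the continuum, or for any polaron model without a small parameter. The same holds for Lifshits tails. Theorem~\ref{thm:loc} covers every $\alpha$ and arbitrarily weak disorder, and it determines the spectral type. On the other hand, \cite{MS18} also reaches higher energies in the lattice model. We make no claim above $E_1$, nor for phonons without a gap.

The idea of the proof is taken from the work of Kirsch and Warzel \cite{KW06} on random surface potentials. Their background operator is periodic in some directions and binds in the others. They represent it as a Dirichlet form by means of a positive periodic ground state. Harnack's inequality and the comparison principle of \cite{KS87} then reduce it to an operator in which the periodic directions separate.

The operator $\Hp$ has the same structure: it is periodic under the $T_i$, and the phonon cloud is bound to the electron. But there are now infinitely many transverse variables, and no uniform Harnack inequality is available for them. We proceed in two steps instead.
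\begin{itemize}
\item Every state of low energy has a definite part of its norm in the zero-phonon sector (Proposition~\ref{prop:vac}).
\item Eliminating the other sectors gives a non-local periodic operator on $L^2(\R^d)$. Its ground state does obey a Harnack inequality (Lemma~\ref{lem:Har}).
\end{itemize}
The outcome is Theorem~\ref{thm:comp}. It bounds the eigenvalue count of the polaron by that of a bare electron, with no phonons and no periodic potential.

Let us name the other sources. The use of Jensen's inequality in Proposition~\ref{prop:vac} rests on the mixed Poisson law of the boson number, which is familiar from the Nelson model \cite{BHLMS02}. The special role of the phonon vacuum also underlies the renewal approach to the translation-invariant polaron \cite{MV20,Po23}. Section~\ref{sec:loc} adapts the multiscale analysis of \cite{FS83,DK89} and the arguments for dynamical localization in \cite{DS01,GK01}. These were not formulated for infinitely many internal degrees of freedom, so we give complete proofs.

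\section{The polaron in a periodic potential}
\subsection{Basic properties}\label{sub:basic}
Let $\cQ:=H^1(\R^d;\mathcal F)\cap\mathrm{dom}\,\cN^{1/2}$, and let $\cQ(\Lambda)$ be its intersection with $H^1_0(\Lambda;\mathcal F)$. For real $w\in L^2(\R^d)$ and $\Psi\in\cQ$ one has
\begin{equation}\label{eq:LY}
 |\la\Psi,a(w_x)\Psi\ra|\le\min\big\{\|w\|_2\|\Psi\|,\;C\|w\|_{H^{-1}}\|\Psi\|_{H^1}\big\}\,\big\|(\cN+1)^{1/2}\Psi\big\| .
\end{equation}
The first bound is elementary. The second goes back to Lieb and Yamazaki \cite{LY58} (see also \cite{GW16}). To obtain it, write $w=w_0+\operatorname{div}w_1$ with $\|w_0\|_2^2+\|w_1\|_2^2=\|w\|_{H^{-1}}^2$ and integrate by parts in $x$.

For $\sigma\ge0$ define $v^\sigma$ by $\widehat{v^\sigma}(k)=e^{-\sigma|k|^2}\hat v(k)$. For $\sigma>0$ this is a non-negative function in $L^2$, and $v^\sigma\to v$ in $H^{-1}$ as $\sigma\downarrow0$. By \eqref{eq:LY} the interaction forms converge, in the norm of bounded forms on $\cQ$. Their limit defines the interaction in \eqref{eq:H}.

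Now split $v^\sigma=v^{\sigma+\tau}+(v^\sigma-v^{\sigma+\tau})$ with $\tau>0$ small. The first part has $L^2$-norm at most $\|v^\tau\|_2$, and the second has $H^{-1}$-norm at most $\|v-v^\tau\|_{H^{-1}}$. Hence there is $b>0$ such that
\begin{equation}\label{eq:formbd}
 \tfrac12(-\Delta+\cN)-b\;\le\;\Hp^\sigma\;\le\;\tfrac32(-\Delta+\cN)+b\qquad\text{for all }\sigma\ge0 .
\end{equation}
The superscript means that $v$ is replaced by $v^\sigma$. In particular, the form $\fh$ of $H$ is closed on $\cQ$ and on $\cQ(\Lambda)$, which defines $H$ and $H_\Lambda$.

We set $E_0^\sigma:=\inf\spec\Hp^\sigma$ and denote the form of $\Hp^\sigma-E_0^\sigma$ by $\fq^\sigma$, with $\fq:=\fq^0$. Then $E_0^\sigma\to E_0$, and $\fq^\sigma\to\fq$ on $\cQ$. Moreover $|E_0^\sigma|\le b$, so that
\begin{equation}\label{eq:apriori}
 \|\nabla\Psi\|^2+\la\Psi,\cN\Psi\ra\le2\fq^\sigma(\Psi)+4b\|\Psi\|^2 .
\end{equation}
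\emph{None of the constants below depends on $\sigma$.}

The interaction commutes with functions of $x$. For bounded real Lipschitz functions $\theta(x)$ this gives the familiar identities
\begin{align}
 \fh(\theta\Phi,\Psi)-\fh(\Phi,\theta\Psi)&=\la\Phi\nabla\theta,\nabla\Psi\ra-\la\nabla\Phi,\Psi\nabla\theta\ra,\label{eq:comm}\\
 \fh(\theta\Psi)&=\operatorname{Re}\fh(\theta^2\Psi,\Psi)+\|\Psi\nabla\theta\|^2 .\label{eq:IMS}
\end{align}

Finally, we write $\Psi\ge0$ if all components $\Psi^{(n)}$ are non-negative, and we define $|\Psi|$ componentwise. For $w\ge0$ the operators $a(w)$ and $a^*(w)$ preserve positivity. Hence
\begin{equation}\label{eq:BD}
 \fq^\sigma(|\Psi|)\le\fq^\sigma(\Psi).
\end{equation}

\subsection{Weight of the phonon vacuum}
Let $P$ be the projection onto the zero-phonon sector. We identify $P\Psi$ with $\Psi^{(0)}\in L^2(\R^d)$.

\begin{proposition}\label{prop:vac}
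There is $\delta_0\in\,]0,1]$ such that for all $\sigma\ge0$ and $\Psi\in\cQ$
\begin{equation}\label{eq:vac}
 \fq^\sigma(\Psi)+\|P\Psi\|^2\ge\delta_0\|\Psi\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
It suffices to treat $\sigma>0$, and we omit $\sigma$ from the notation. Put
\[
 M:=2+4b,\qquad t:=\ln(4M)>1,\qquad\delta_0:=\frac{e^{-4M}}{16\,t}.
\]
By \eqref{eq:BD} we may assume that $\Psi\ge0$, $\|\Psi\|=1$ and $\fq(\Psi)\le\delta_0$. Let $\Psi_t:=e^{-t(\Hp-E_0)}\Psi$. The spectral theorem and \eqref{eq:apriori} give
\begin{equation}\label{eq:near}
 \la\Psi,\Psi_t\ra\ge1-t\delta_0,\qquad\|\Psi-\Psi_t\|^2\le t\delta_0,\qquad\la\Psi,\cN\Psi\ra\le M,\qquad\la\Psi_t,\cN\Psi_t\ra\le M .
\end{equation}

We use the Feynman--Kac formula for square-integrable form factors in its normal-ordered form (see \cite{GMM17,MM18}). Let $\beta$ be Brownian motion with generator $\Delta$, and let $\mathbf E_x$ be its expectation when started at $x$. The formula states that
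\begin{equation}\label{eq:FK}
 \Psi_t(x)=\mathbf E_x\Big[e^{S}\,e^{a^*(\xi)}\,e^{-t\cN}\,e^{a(\eta)}\,\Psi(\beta_t)\Big],
\end{equation}
where
\begin{gather*}
 \xi:=\int_0^te^{-s}v_{\beta_s}\,ds\ge0,\qquad\eta:=\int_0^te^{-(t-s)}v_{\beta_s}\,ds\ge0,\\
 S:=\int_0^t\big(E_0-\Up(\beta_s)\big)ds+\iint_{0<s<s'<t}e^{-(s'-s)}\la v_{\beta_s},v_{\beta_{s'}}\ra\,ds\,ds' .
\end{gather*}
Define $\Phi$ by \eqref{eq:FK} with $e^{-t\cN}$ replaced by $P$. This keeps only those histories in which all the initial phonons are absorbed. All factors preserve positivity, so $0\le\Phi\le\Psi_t$. For the same reason the rearrangements below are justified by Tonelli's theorem.

We first show that $\Phi$ is not small. Let $a_y$ annihilate a phonon at $y$. On each sector we have
\[
 0\le e^{-t\cN}-P\le\cN e^{-t\cN}=e^{-t}\int a_y^*\,e^{-t\cN}a_y\,dy .
\]
The operator $a_y$ commutes with $e^{a(\eta)}$, and $a_y^*$ commutes with $e^{a^*(\xi)}$. Applying \eqref{eq:FK} to $a_y\Psi$, we therefore get
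\[
 \la\Psi,\Psi_t-\Phi\ra\le e^{-t}\int\big\la a_y\Psi,e^{-t(\Hp-E_0)}a_y\Psi\big\ra\,dy\le e^{-t}\la\Psi,\cN\Psi\ra\le\tfrac14 .
\]
Together with \eqref{eq:near} this yields $\|\Phi\|\ge\la\Psi,\Phi\ra\ge\frac12$.

Next we bound the vacuum part of $\Phi$. We have $\Phi(x)=\mathbf E_x[\,Z\,e^{a^*(\xi)}\Omega\,]$ with the scalar weight $Z:=e^S\la\Omega,e^{a(\eta)}\Psi(\beta_t)\ra\ge0$. Take two independent paths from $x$ with the weight $ZZ'$, and integrate over $x$. Let $\nu$ be the resulting distribution of $r=\la\xi,\xi'\ra\ge0$. It is a positive measure, and
\[
 \|P\Phi\|^2=\int d\nu,\qquad\|\Phi\|^2=\int e^r\,d\nu,\qquad\la\Phi,\cN\Phi\ra=\int re^r\,d\nu .
\]
Jensen's inequality for the probability measure $\|\Phi\|^{-2}e^rd\nu$ gives
\[
 \|P\Phi\|^2\ge\|\Phi\|^2\exp\Big(-\frac{\la\Phi,\cN\Phi\ra}{\|\Phi\|^2}\Big)\ge\tfrac14e^{-4M}.
\]
Here we used $\la\Phi,\cN\Phi\ra\le\la\Psi_t,\cN\Psi_t\ra\le M$.

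Since $P\Psi_t\ge P\Phi\ge0$, we conclude that $\|P\Psi\|\ge\frac12e^{-2M}-(t\delta_0)^{1/2}=\frac14e^{-2M}$. Thus $\|P\Psi\|^2\ge\delta_0$.
\end{proof}

\subsection{Comparison estimate}
From now on $\delta:=\delta_0/4$. The following theorem is the counterpart of the gap estimate in \cite{KW06}. Both the Lifshits tail and the Wegner estimate will be derived from it.

\begin{theorem}\label{thm:comp}
There is $K<\infty$ such that
\begin{equation}\label{eq:comp}
 N\big(H_{\mathrm{per},\Lambda}+Y,\;E_0+\eps\big)\le N\big(-\Delta_\Lambda+Y,\;K\eps\big)
\end{equation}
for every bounded open $\Lambda\subset\R^d$, every bounded function $Y\ge0$ of $x$, and $0<\eps\le\delta$. Here $-\Delta_\Lambda$ is the Dirichlet Laplacian on $L^2(\Lambda)$.
\end{theorem}

The proof takes three lemmas. In all of them $\sigma>0$ is fixed, and we omit it from the notation. We begin by eliminating the phonons.

\begin{lemma}\label{lem:eff}
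There is a self-adjoint, positivity preserving operator $\Sigma$ on $L^2(\R^d)$, which commutes with $\Z^d$-translations and obeys $\|\Sigma\|\le C$, such that for all $\varphi\in H^1(\R^d)$
\begin{equation}\label{eq:eff}
 \min_{\Psi\in\cQ,\;P\Psi=\varphi}\fq(\Psi)=\la\varphi,H_{\mathrm{eff}}\,\varphi\ra,\qquad H_{\mathrm{eff}}:=-\Delta+\Up-E_0-\Sigma .
\end{equation}
In particular $H_{\mathrm{eff}}\ge0$.
\end{lemma}

\begin{proof}
Let $H'$ be the operator associated with the restriction of $\fq$ to $(1-P)\cQ$. Proposition~\ref{prop:vac} gives $H'\ge\delta_0$. Combined with \eqref{eq:apriori}, this gives $H'\ge c(1-\Delta)$. By \eqref{eq:BD} and the Beurling--Deny criterion \cite[Thm.~XIII.50]{RS4}, $(H')^{-1}$ preserves positivity.

Let $A$ map $\varphi\in L^2(\R^d)$ to the one-phonon state $v(y-x)\varphi(x)$. For $\Psi=\varphi\oplus\Psi'$ we have
\[
 \fq(\Psi)=\la\varphi,(-\Delta+\Up-E_0)\varphi\ra-2\operatorname{Re}\la A\varphi,\Psi'\ra+\la\Psi',H'\Psi'\ra .
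\]
Minimizing over $\Psi'$ yields \eqref{eq:eff} with $\Sigma:=A^*(H')^{-1}A$. This operator preserves positivity. It is periodic, because the $T_i$ commute with $H'$ and intertwine $A$ with the translations. Finally,
\[
 0\le\Sigma\le c^{-1}A^*(1-\Delta)^{-1}A .
\]
The right side is the Fourier multiplier $c^{-1}\int|\widehat{v^\sigma}(k)|^2(1+|p-k|^2)^{-1}dk$, which is bounded uniformly in $\sigma$ by F.2.
\end{proof}

Since $\Sigma$ preserves positivity, it extends to non-negative measurable functions by monotone limits. The next lemma provides the substitute for Harnack's inequality. Let $\T:=\R^d/\Z^d$.

\begin{lemma}\label{lem:Har}
There are $\lambda\ge0$ and $\psi\in H^2(\T)$ with
\begin{equation}\label{eq:Har}
 (-\Delta+\Up-E_0)\psi=\Sigma\psi+\lambda\psi,\qquad C_1\le\psi\le C_2 ,
\end{equation}
where $C_1,C_2>0$ are independent of $\sigma$.
\end{lemma}

\begin{proof}
Let $\varphi,\varphi'\in L^2(\T)$ be non-negative, and regard them as periodic functions. The numbers $s_j:=\la\chi_0\varphi',\Sigma\chi_j\varphi\ra$ are non-negative. By periodicity and monotone convergence,
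\begin{equation}\label{eq:Folner}
 \int_\T\varphi'\,\Sigma\varphi=\sum_{j\in\Z^d}s_j=\lim_{L\to\infty}\frac{\la1_{\Lambda_L}\varphi',\Sigma1_{\Lambda_L}\varphi\ra}{|\Lambda_L|}.
\end{equation}
Thus $\Sigma$ induces a self-adjoint, positivity preserving operator on $L^2(\T)$ of norm at most $\|\Sigma\|$.

The operator $-\Delta+\Up-E_0-\Sigma$ on $L^2(\T)$ has compact resolvent, and its form does not increase when a function is replaced by its modulus. It therefore has a normalized ground state $\psi\ge0$. Call the eigenvalue $\lambda$.

The constant trial function shows that $\lambda\le\|\Up-E_0\|_\infty$. To see that $\lambda\ge0$, choose a $1$-Lipschitz function $\theta$ with $1_{\Lambda_L}\le\theta\le1_{\Lambda_{L+1}}$. Positivity of $\Sigma$ and \eqref{eq:Folner} give
\[
 0\le\la\theta\psi,H_{\mathrm{eff}}\,\theta\psi\ra\le|\Lambda_L|\,(\lambda+o(1))\qquad(L\to\infty).
\]

The eigenvalue equation now implies $\|\Delta\psi\|_{L^2(\T)}\le C$. As $d\le3$, Sobolev's inequality gives $\psi\le C_2$. Consequently $\int_\T\psi\ge1/C_2$.

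For the lower bound put $\tau:=\|\Up\|_\infty+b+1$. Since $\Sigma\psi\ge0$ and $\lambda\ge0$, we have $(-\Delta+\tau)\psi\ge\psi$. The Green function of $-\Delta+\tau$ on $\T$ is bounded below by some $c>0$. Hence $\psi\ge c\int_\T\psi\ge c/C_2=:C_1$.
\end{proof}

Because $\psi\in H^2(\T)$ and $d\le3$, multiplication by $1/\psi$ is bounded on $H^1(\R^d)$ and on $H^1_0(\Lambda)$. We can now compare Dirichlet forms.

\begin{lemma}\label{lem:form}
Let $K:=4C_2^2/(C_1^2\delta_0)$, let $Y\ge0$ be bounded, and let $0<\eps\le\delta$. Suppose that $\Psi\in\cQ\setminus\{0\}$ satisfies $\fq(\Psi)+\la\Psi,Y\Psi\ra\le2\eps\|\Psi\|^2$. Then $g:=P\Psi/\psi$ is not zero, and
\begin{equation}
 \|\nabla g\|^2+\la g,Yg\ra\le K\eps\|g\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}\label{eq:GSR}
 \la\psi g,H_{\mathrm{eff}}\,\psi g\ra\ge\int\psi^2|\nabla g|^2\qquad\text{whenever }\psi g\in H^1(\R^d).
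\end{equation}
By density we may assume $\psi g\in C_0^\infty(\R^d)$. Integration by parts and \eqref{eq:Har} give
\[
 \la\psi g,(-\Delta+\Up-E_0)\psi g\ra=\int\psi^2|\nabla g|^2+\int|g|^2\,\psi\,(\Sigma\psi+\lambda\psi).
\]
It remains to see that $\la\psi g,\Sigma\psi g\ra\le\int|g|^2\psi\,\Sigma\psi$, which is the Schur test. For a simple function $g=\sum_jg_j1_{B_j}$ it follows from $|g_jg_k|\le\frac12(|g_j|^2+|g_k|^2)$, since the matrix $\la\psi1_{B_j},\Sigma\psi1_{B_k}\ra$ is symmetric with non-negative entries. Uniform approximation gives the general case. This proves \eqref{eq:GSR}.

Now let $g=P\Psi/\psi$. From \eqref{eq:eff}, \eqref{eq:GSR} and $Y\ge0$ we obtain
\[
 C_1^2\big(\|\nabla g\|^2+\la g,Yg\ra\big)\le\fq(\Psi)+\la\Psi,Y\Psi\ra\le2\eps\|\Psi\|^2 .
\]
Since $2\eps\le\delta_0/2$, Proposition~\ref{prop:vac} gives $\frac12\delta_0\|\Psi\|^2\le\|P\Psi\|^2\le C_2^2\|g\|^2$. The two inequalities prove the lemma.
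\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
Let $\mathcal V\subset\cQ(\Lambda)$ be a finite-dimensional subspace on which $\fq+Y\le\eps$. For small $\sigma>0$ we have $\fq^\sigma+Y\le2\eps$ on $\mathcal V$. By Lemma~\ref{lem:form}, the map $\Psi\mapsto P\Psi/\psi$ takes $\mathcal V$ injectively onto a subspace of $H^1_0(\Lambda)$ on which $-\Delta+Y\le K\eps$. The min-max principle gives \eqref{eq:comp}.
\end{proof}

\subsection{Appendix: A parabolic bound for the lowest band}
We record a by-product which is not used later. Decompose the group $(T_i)$ according to the quasi-momentum $k\in[-\pi,\pi[^d$. Let $\mathcal H_s$ be the spectral subspace on which $k$ has Euclidean length at least $s$.

\begin{proposition}
On $\mathcal H_s$ one has $\Hp\ge E_0+\min\{\delta,s^2/K\}$.
\end{proposition}

\begin{proof}
Let $0\ne\Psi\in\cQ\cap\mathcal H_s$ satisfy $\fq(\Psi)\le\eps\|\Psi\|^2$ with $0<\eps\le\delta$. Apply Lemma~\ref{lem:form} with $Y=0$ and $\sigma$ small. The map $\Psi\mapsto g$ intertwines the $T_i$ with the lattice translations. Hence $\hat g$ vanishes within distance $s$ of $2\pi\Z^d$, and $s^2\|g\|^2\le\|\nabla g\|^2\le K\eps\|g\|^2$.
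\end{proof}

In this sense the polaron has a finite effective mass in every bounded periodic potential. For $\Up=0$ this is known; see \cite{DyS20,Po23}.

\section{Proof of Lifshits tails}
\subsection{Existence of the integrated density of states}
Let $\Lambda$ be a box made of unit cells. Theorem~\ref{thm:comp} with $Y=W$ gives the deterministic bound
\begin{equation}\label{eq:Weyl}
 N(H_\Lambda,E_0+\delta)\le N(-\Delta_\Lambda,K\delta)\le C|\Lambda| .
\end{equation}
In particular, the spectrum of $H_\Lambda$ below $E_0+\delta$ is discrete.

The form $\fh$ does not couple states in which the electron lies in disjoint boxes. So the stationary process $\Lambda\mapsto N(H_\Lambda,E)$ is superadditive. The ergodic theorem of Akcoglu and Krengel \cite{AK81} now yields Theorem~\ref{thm:IDS}, together with the inequality
\begin{equation}\label{eq:basic}
 \PP\big\{\inf\spec H_{\Lambda_L}\le E\big\}\le\EE\big[N(H_{\Lambda_L},E)\big]\le|\Lambda_L|\,N(E),\qquad E\le E_0+\delta .
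\end{equation}

\subsection{Upper bound}
Let $N_{\mathrm{el}}$ be the integrated density of states of the ordinary alloy-type operator $-\Delta+W$ on $L^2(\R^d)$. Theorem~\ref{thm:comp} implies $N(E_0+\eps)\le N_{\mathrm{el}}(K\eps)$ for $0<\eps\le\delta$.

We use the classical Lifshits bound \cite{KM83,KS86} (see also \cite[Ch.~2]{St01}). It states that under R1 and R2, for each $s<d/2$, one has $N_{\mathrm{el}}(\eps)\le\exp(-\eps^{-s})$ for all small $\eps>0$. Therefore
\begin{equation}\label{eq:upper}
 N(E_0+\eps)\le\exp(-\eps^{-s})\qquad\text{for each $s<d/2$ and all small $\eps>0$.}
\end{equation}
Assumption R3 has not been used here.

\subsection{Lower bound}\label{sub:lower}
Choose functions $\theta_j$, $j\in\Z^d$, supported in $\Lambda_L(Lj)$, such that $\sum_j\theta_j^2=1$ and $\sum_j|\nabla\theta_j|^2\le CL^{-2}$. The restrictions of $\Hp$ to these cubes are unitarily equivalent. Summing the identity \eqref{eq:IMS} for $\Hp$ over $j$, we find
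\begin{equation}\label{eq:trial}
 \inf\spec H_{\mathrm{per},\Lambda_L}\le E_0+CL^{-2}.
\end{equation}
Almost surely there are arbitrarily large cubes on which $W$ is arbitrarily small. So \eqref{eq:trial} and $H\ge\Hp$ prove Proposition~\ref{prop:bottom}.

Now take $L:=\lceil(2C/\eps)^{1/2}\rceil$. If $\rho_i\le\eps/(2\|f\|_\infty)$ for all sites $i\in\Lambda_L$, then $\inf\spec H_{\Lambda_L}\le E_0+\eps$. By \eqref{eq:basic} and R3,
\[
 N(E_0+\eps)\ge\frac1{|\Lambda_L|}\Big(\frac{\eps}{2\|f\|_\infty}\Big)^{\kappa|\Lambda_L|}\ge\exp\big(-C'\eps^{-d/2}|\ln\eps|\big)
\]
for small $\eps$. Together with \eqref{eq:upper} this proves Theorem~\ref{thm:Lif}. \qed

\section{Proof of localization}\label{sec:loc}
We assume R4 throughout this section. Although all cubes share the same phonon field, $H_\Lambda$ depends only on the $\rho_i$ with $i\in\Lambda$. The operators belonging to disjoint cubes are therefore independent. We write $G_\Lambda(E):=(H_\Lambda-E)^{-1}$.

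\subsection{Deterministic estimates}
For $\Lambda=\Lambda_L(x)$ let $\chi^{\mathrm{out}}$ be the indicator function of the belt $\Lambda_L(x)\setminus\Lambda_{L-1}(x)$. We say that $\Psi\in\cQ$ is a \emph{solution in $\Lambda$} at energy $E$ if $(\fh-E)(\Phi,\Psi)=0$ for all $\Phi\in\cQ(\Lambda)$.

\begin{lemma}\label{lem:SL}
There is $C\ge1$ such that the following holds with $\Gamma_L:=CL^d$. Let $\Lambda=\Lambda_L(x)$ with $L\ge1$, and let $E\le E_0+1$ lie outside $\spec H_\Lambda$. If $\Psi$ is a solution in $\Lambda$ at energy $E$ and $|z-x|<L$, then
\begin{equation}\label{eq:SL}
 \|\chi_z\Psi\|\le\Gamma_L\,\big\|\chi^{\mathrm{out}}G_\Lambda(E)\chi_z\big\|\,\max_{|z'-x|=L}\|\chi_{z'}\Psi\| .
\end{equation}
\end{lemma}

\begin{proof}
Choose $\theta\in C_0^\infty(\Lambda)$ equal to one on $\Lambda_{L-1}(x)$, with a uniformly bounded gradient supported in the middle third of the belt. Let $\Xi=\chi_z\Xi$ and $\Phi:=G_\Lambda(E)\Xi$. Then
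\[
 \la\Xi,\Psi\ra=(\fh-E)(\Phi,\theta\Psi),\qquad(\fh-E)(\theta\Phi,\Psi)=0 .
\]
By \eqref{eq:comm}, $|\la\Xi,\Psi\ra|$ is at most a constant times the product of the $H^1$-norms of $\Phi$ and $\Psi$ on $\supp\nabla\theta$.

Both $\Phi$ and $\Psi$ are solutions in the open belt. Let $\tilde\theta$ be a cutoff supported there and equal to one on $\supp\nabla\theta$. By \eqref{eq:formbd} and \eqref{eq:IMS},
\[
 \tfrac12\|\nabla(\tilde\theta\Psi)\|^2\le\|\Psi\nabla\tilde\theta\|^2+(b+E)\|\tilde\theta\Psi\|^2\le C\|\chi^{\mathrm{out}}\Psi\|^2,
\]
and the same holds for $\Phi$. Hence $|\la\Xi,\Psi\ra|\le C\|\chi^{\mathrm{out}}\Phi\|\,\|\chi^{\mathrm{out}}\Psi\|$, which implies \eqref{eq:SL}.
\end{proof}

Applying \eqref{eq:IMS} with $\theta=e^{\gamma\dist(\cdot,\Lambda_0(x))}$ gives the Combes--Thomas bound
\begin{equation}\label{eq:CT}
 \big\|\chi^{\mathrm{out}}G_\Lambda(E)\chi_x\big\|\le\gamma^{-2}e^{-\gamma(L-1)}\qquad\text{if }H_\Lambda\ge E+2\gamma^2,\quad\Lambda=\Lambda_L(x).
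\end{equation}

We also need a local version of \eqref{eq:Weyl}. It cannot come from the heat semigroup, which is not locally compact on $\mathcal H$.

\begin{lemma}\label{lem:trace}
Let $\Lambda$ be any cube, and let $(\Psi_n)$ be orthonormal eigenvectors of $H_\Lambda$ with eigenvalues at most $E_0+\delta$. Then $\sum_n\|\chi_z\Psi_n\|^2\le C$, where $C$ does not depend on $\Lambda$, $z$ or the realization.
\end{lemma}

\begin{proof}
Let $\theta(x):=\exp(-\sqrt\delta\,|x-z|_2)$, where $|\cdot|_2$ is the Euclidean norm, and put $\varphi_n:=\theta P\Psi_n$. By \eqref{eq:IMS} and $W\ge0$ we have $\fq(\theta\Psi_n)\le2\delta\|\theta\Psi_n\|^2$. Proposition~\ref{prop:vac} and \eqref{eq:apriori} then give
\[
 \|\theta\Psi_n\|^2\le\frac2{\delta_0}\|\varphi_n\|^2,\qquad\|\nabla\varphi_n\|^2\le C'\|\varphi_n\|^2 .
\]
Let $\Pi$ be the spectral projection of $-\Delta$ onto $[0,2C']$. The second inequality implies $\|\varphi_n\|^2\le2\|\Pi\varphi_n\|^2$. Therefore $\sum_n\|\theta\Psi_n\|^2\le4\delta_0^{-1}\|\Pi\theta\|_{\mathrm{HS}}^2$. This Hilbert--Schmidt norm on $L^2(\R^d)$ is finite and independent of $z$. Since $\chi_z\le C\theta$, the lemma follows.
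\end{proof}

\subsection{Wegner estimate}
We combine Theorem~\ref{thm:comp} with Stollmann's argument \cite{St00}. That a lifting of the ground-state energy can replace the covering condition was observed in \cite{BLS11}.

\begin{proposition}\label{prop:Wegner}
There are $\delta_1\in\,]0,\delta/5]$ and $C$ such that for all cubes $\Lambda$, all $E\le E_0+\delta_1$ and all $0<\eta\le\delta_1$
\begin{equation}\label{eq:Wegner}
 \PP\big\{\dist(E,\spec H_\Lambda)\le\eta\big\}\le C|\Lambda|^2\eta^\mu .
\end{equation}
\end{proposition}

\begin{proof}
Let $Y:=\sum_if(\cdot-i)$. This is periodic, non-negative and not zero, so $\inf\spec(-\Delta+Y)>0$. By Theorem~\ref{thm:comp} there is $\delta_1\le\delta/5$ with $H_\Lambda+Y\ge E_0+5\delta_1$ for all $\Lambda$. For $0\le t\le1$ it follows that
\[
 H_\Lambda+tY\ge(1-t)H_\Lambda+t(E_0+5\delta_1).
\]
Let $\lambda_n(\rho)$ be the $n$-th min-max value of $H_\Lambda$, and take $t:=\eta/\delta_1$. If $|\lambda_n(\rho)-E|\le\eta$, then raising all the $\rho_i$ by $t$ increases $\lambda_n$ by at least $3\eta$. This takes it above $E+\eta$.

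Raise the $\rho_i$, $i\in\Lambda$, one at a time in a fixed order. The level $E+\eta$ is crossed at some step $i$. Since $\lambda_n$ is non-decreasing in $\rho_i$, for fixed values of the other variables this confines $\rho_i$ to an interval of length $t$. By R4, the event $|\lambda_n-E|\le\eta$ thus has probability at most $C|\Lambda|t^\mu$. By \eqref{eq:Weyl}, only $n\le C|\Lambda|$ can contribute.
\end{proof}

\subsection{Multiscale analysis}
We call $\Lambda=\Lambda_L(x)$ \emph{$(m,E)$-regular} if $E\notin\spec H_\Lambda$ and
\[
 \Gamma_L\,\|\chi^{\mathrm{out}}G_\Lambda(E)\chi_x\|\le e^{-mL},
\]
and \emph{$(m,E)$-singular} otherwise. By Lemma~\ref{lem:SL}, every solution in a regular cube obeys
\begin{equation}\label{eq:step}
 \|\chi_x\Psi\|\le e^{-mL}\max_{|z-x|=L}\|\chi_z\Psi\| .
\end{equation}

Fix a large integer $L_0$ and set
\[
 L_{k+1}:=L_k^2,\qquad\eps:=L_0^{-1/2},\qquad J:=\,]E_0-\eps,E_0+\eps[\,.
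\]
We consider the statement
\medskip
\begin{itemize}
\item[] $\mathbf M(L,m)$: \ whenever $|x-y|>2L$, the probability that there is an $E\in J$ for which both $\Lambda_L(x)$ and $\Lambda_L(y)$ are $(m,E)$-singular is at most $\exp(-L^{1/5})$.
\end{itemize}

\begin{proposition}\label{prop:MSA}
If $L_0$ is large enough, then $\mathbf M(L_k,m)$ holds for all $k\ge0$, with $m:=\frac14L_0^{-1/4}$.
\end{proposition}

\begin{proof}
\emph{Initial scale.} We use \eqref{eq:basic} and \eqref{eq:upper} with $s=9/20$. They show that $H_{\Lambda_{L_0}}\ge E_0+3\eps$ outside an event of probability at most $\exp(-L_0^{1/5})$. When this inequality holds, \eqref{eq:CT} with $\gamma=L_0^{-1/4}$ shows that the cube is $(2m,E)$-regular for all $E\in J$. This proves $\mathbf M(L_0,2m)$.

\emph{Induction step.} Let $\ell\ge L_0$, $L:=\ell^2$ and $m\le m'\le1$. We claim that
\begin{equation}\label{eq:ind}
 \mathbf M(\ell,m')\quad\text{implies}\quad\mathbf M\big(L,\,m'-15\,\ell^{-1/2}\big).
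\end{equation}
This suffices, because $15\sum_kL_k^{-1/2}\le m$ for large $L_0$.

Let $|x-y|>2L$ and $n:=\lceil\ell^{1/2}\rceil$. We remove two kinds of events.

The first is that, for some $E\in J$, there are $2n$ disjoint $(m',E)$-singular cubes $\Lambda_\ell(z)$ whose centers all lie in $\Lambda_L(x)$, or all lie in $\Lambda_L(y)$. Group these cubes in pairs. By independence and $\mathbf M(\ell,m')$, the probability is at most
\[
 2\big(|\Lambda_L|^2e^{-\ell^{1/5}}\big)^n\le2\exp(-L^{1/4}).
\]

The second is that, for some $E\in J$ and some $r,r'\le L$, both $\spec H_{\Lambda_r(x)}$ and $\spec H_{\Lambda_{r'}(y)}$ come within $\exp(-L^{1/4})$ of $E$. Condition on the variables in $\Lambda_L(y)$, and apply \eqref{eq:Wegner} at each of the at most $CL^d$ relevant eigenvalues of $H_{\Lambda_{r'}(y)}$. The probability is at most $CL^{3d+2}\exp(-\mu L^{1/4})$.

For large $L_0$ the two probabilities add up to less than $\exp(-L^{1/5})$. Suppose that neither event occurs, and fix $E\in J$. After exchanging $x$ and $y$ if necessary, we have
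\begin{equation}\label{eq:NR}
 \|G_{\Lambda_r(x)}(E)\|\le e^{\sqrt\ell}\qquad\text{for all }r\le L .
\end{equation}
We show that $\Lambda_L(x)$ is regular by descending through concentric cubes, as in \cite{CS14}.

Let $\Psi:=G_{\Lambda_L(x)}(E)\,\chi^{\mathrm{out}}\,\Xi$ with $\|\Xi\|=1$. This is a solution in $\Lambda_{L-1}(x)$. Put $u(r):=\max_{|z-x|\le r}\|\chi_z\Psi\|$, a non-decreasing function of $r$. We may assume $\Gamma_L\le e^{\sqrt\ell}$. Lemma~\ref{lem:SL} and \eqref{eq:NR} give
\[
 u(r)\le e^{2\sqrt\ell}\max_{|z-x|=r}\|\chi_z\Psi\|,\qquad1\le r<L .
\]
Let $r=j\ell$ with $1\le j\le\ell-2$. If all the cubes $\Lambda_\ell(z)$ with $|z-x|=r$ are $(m',E)$-regular, then \eqref{eq:step} yields
\begin{equation}\label{eq:descent}
 u(r)\le e^{2\sqrt\ell-m'\ell}\,u(r+\ell).
\end{equation}

A maximal disjoint family of singular cubes centered in $\Lambda_L(x)$ has fewer than $2n$ members. Every singular center in $\Lambda_L(x)$ lies within distance $2\ell$ of one of their centers. So \eqref{eq:descent} holds for all but at most $10n$ values of $j$. Also $u\le e^{\sqrt\ell}$ by \eqref{eq:NR}, and $m'\ell\ge2\sqrt\ell$. Hence
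\[
 \Gamma_L\|\chi_x\Psi\|\le\exp\Big(2\sqrt\ell-\big(m'\ell-2\sqrt\ell\big)\big(\ell-2-10n\big)\Big)\le\exp\big(-(m'-15\,\ell^{-1/2})L\big).
\]
As the resolvent is self-adjoint, this proves \eqref{eq:ind}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:loc}}
We take $E_1:=E_0+\eps/2$, so that $I\subset J$. Let
\[
 Q(x,y):=\sup_{|F|\le1}\|\chi_xF(H)1_J(H)\chi_y\|\le1 .
\]

\emph{Dynamical localization.} Suppose $2L_k<|x-y|\le2L_{k+1}$. Consider the event that for every $E\in J$ one of $\Lambda_{L_k}(x)$, $\Lambda_{L_k}(y)$ is $(m,E)$-regular. Let $\Lambda$ be a cube containing both. Let $(\Psi_n)$ be an orthonormal eigenbasis of $H_\Lambda$ for the spectrum in $J$. Each $\Psi_n$ satisfies \eqref{eq:step} at $x$ or at $y$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:trace},
\[
 \sum_n\|\chi_x\Psi_n\|\,\|\chi_y\Psi_n\|\le CL_k^{d/2}e^{-mL_k}.
\]
The left side dominates $\|\chi_xF(H_\Lambda)\chi_y\|$ for every continuous $F$ with $|F|\le1$ and compact support in $J$.

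Vectors with compact support in $x$ form a core for $\fh$. Hence $F(H_\Lambda)1_\Lambda\to F(H)$ strongly as $\Lambda\uparrow\R^d$, and the bound carries over to $H$. The total variation of a complex measure on the open interval $J$ is computed by such functions $F$. So the bound holds for $Q(x,y)$ as well. Proposition~\ref{prop:MSA} now gives
\[
 \EE\,Q(x,y)\le CL_k^{d/2}e^{-mL_k}+\exp(-L_k^{1/5}).
\]
Since $L_k\ge(|x-y|/2)^{1/2}$, this proves \eqref{eq:corr}. Summation over $x$ and $y$ gives \eqref{eq:mom}.

\emph{Pure point spectrum.} The same strong convergence, Lemma~\ref{lem:trace} and Fatou's lemma show that $\chi_z1_J(H)$ is a Hilbert--Schmidt operator for every $z$. Moreover, almost surely $\sum_xQ(x,y)<\infty$ for all $y$.

Let $J_c$ be $J$ with the eigenvalues of $H$ removed, and let $\Phi:=1_{J_c}(H)\chi_y\Xi$ with $\|\Xi\|=1$. For all $R$ and $t$,
\[
 \|\Phi\|\le\big\|1_{\Lambda_R}1_J(H)e^{-itH}\Phi\big\|+\sum_{|x|>R}Q(x,y).
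\]
The operator $1_{\Lambda_R}1_J(H)$ is compact and $\Phi$ has a continuous spectral measure. By the RAGE theorem, the time average of the first term tends to zero. Letting $R\to\infty$ we get $\Phi=0$. These vectors span a dense subspace of the range of $1_{J_c}(H)$, so there is no continuous spectrum in $J$.

\emph{Exponential decay.} By Proposition~\ref{prop:MSA} and the Borel--Cantelli lemma, almost surely the following holds for every $y\in\Z^d$ and all large $k$. If $E\in J$ and $\Lambda_{L_k}(y)$ is $(m,E)$-singular, then all $\Lambda_{L_k}(z)$ with $2L_k<|z-y|\le6L_{k+1}$ are $(m,E)$-regular.

Let $\Psi$ be a normalized eigenvector with eigenvalue $E\in J$, and choose $y$ with $\chi_y\Psi\ne0$. By \eqref{eq:step}, the cube $\Lambda_{L_k}(y)$ is singular for all large $k$. Given a distant point $x$, choose $k$ with $4L_k<|x-y|\le4L_{k+1}$. Starting from $x$, we can apply \eqref{eq:step} $\lfloor|x-y|/(2L_k)\rfloor$ times, since all the centers used lie in the regular annulus. This gives
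\[
 \|\chi_x\Psi\|\le e^{-m|x-y|/4},
\]
and part a) follows with $\gamma=m/4$. \qed

\end{document}
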